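\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bB}{\mathbb B}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\R}{\mathcal R}
\newcommand{\T}{\mathcal T}
\newcommand{\Ct}{\mathcal C^{\rm top}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\De}{\Delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\Si}{\Sigma}
\newcommand{\del}{\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

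\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rmks}{Remarks}
\newtheorem*{problem}{Problem}
\numberwithin{equation}{section}

\begin{document}

\title{On fibered knots of finite concordance order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a fibered knot is topologically slice if and only if its closed monodromy extends over a handlebody. It follows that the topological concordance order of every fibered knot is $1$, $2$ or $\infty$, and can be computed. This applies to the 3--braid knots whose orders were left open by Lisca.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

The subject of this paper is the concordance of fibered knots. Knots are oriented and lie in $S^3$. We write $-K$ for the mirror image of $K$ with its orientation reversed, and call $K$ {\em negative amphichiral} if it is isotopic to $-K$. The smooth and the topological concordance groups are denoted by $\C$ and $\Ct$. It is not known whether every smoothly slice knot is ribbon, whether either group has torsion of order greater than two, or whether every element of order two is represented by a negative amphichiral knot; see~\cite{Liv05}.

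Lisca~\cite{Li17} used Donaldson's theorem to show that a 3--braid knot of finite order in $\C$ lies in one of three families. The first two consist of ribbon knots. Family~(3) consists of amphichiral closures of alternating braids, and he asked for their concordance orders. The double branched covers of many of these knots bound rational balls~\cite{Si20}. Some were nevertheless shown not to be slice by computing twisted Alexander polynomials~\cite{AMM21,Br20}, and this settles sliceness up to twenty crossings~\cite{Br20}.

The knots of Family~(3) are fibered~\cite{St78}. Casson and Gordon~\cite{CG83} proved that the monodromy of a fibered homotopy--ribbon knot extends over a handlebody. Their proof needs the group of the knot to surject onto the group of the disk. For this reason its applications to concordance~\cite{Mi94,Ba16,AR26} assume the slice--ribbon conjecture. For example, Agol and Ren~\cite[Corollary~1.14]{AR26}, following Miyazaki, deduce from the slice--ribbon and smooth Poincar\'e conjectures that no fibered knot has finite order greater than two. We show that the conclusion of the Casson--Gordon theorem holds for an arbitrary slice disk, even a locally flat one.

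We need some terminology. The {\em closed monodromy} of a fibered knot is the monodromy of its zero surgery. A knot is {\em handle--ribbon} if it bounds a smooth disk in a smooth homotopy 4--ball, with exterior built from handles of index at most two. More generally, as in~\cite{AR26}, $J\leq_h K$ means that there is a smooth concordance from $J$ to $K$ in a homotopy $S^3\times I$ whose exterior is built from that of $J$ with 1-- and 2--handles. This is a partial order, and {\em minimal} will always refer to it.

\begin{thm}\label{t:main}
For a fibered knot $K$ the following are equivalent:
\begin{enumerate}
\item $K$ is topologically slice;
\item $K$ bounds a locally flat disk in a $\bZ/2$--homology 4--ball;
\item the closed monodromy of $K$ extends over a handlebody;
\item $K$ is handle--ribbon.
\end{enumerate}
\end{thm}

Combined with the three--dimensional results of~\cite{CL85,Mi94,AR26}, this determines all concordance relations among fibered knots.

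\begin{thm}\label{t:group}
Choose one knot from each pair $\{J,-J\}$ of prime, minimal fibered knots. The subgroup of $\Ct$ generated by fibered knots is the direct sum of the cyclic groups generated by the chosen knots. Such a knot has order two if it is negative amphichiral, and infinite order otherwise.
\end{thm}

\begin{cor}\label{c:order}
The order of a fibered knot in $\Ct$ is $1$, $2$ or $\infty$, and there is an algorithm to compute it. It is finite if and only if the knot is topologically concordant to a negative amphichiral knot. Two fibered knots are topologically concordant if and only if they have a common predecessor for $\leq_h$.
\end{cor}

\begin{cor}\label{c:braid}
A smoothly slice 3--braid knot is handle--ribbon. If a 3--braid knot $K$ has finite order in $\C$, then $K\# K$ is handle--ribbon.
\end{cor}

\begin{rmks}
(1) Corollary~\ref{c:order} solves Lisca's problem algorithmically in $\Ct$. By Theorem~\ref{t:main} the answer is the same for smooth concordance in homotopy spheres. It is therefore the answer in $\C$ if the smooth 4--dimensional Poincar\'e conjecture holds.

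(2) We do not show that our homotopy balls are standard, nor that handle--ribbon knots are ribbon. We also do not obtain a closed--form list of the slice knots in Family~(3).

(3) The last statement of Corollary~\ref{c:order} implies a positive answer to the $\leq_h$ version of~\cite[Question~1.15]{AR26}.
\end{rmks}

What remains of the slice--ribbon conjecture for 3--braid knots would follow from a solution to the following problem.

\begin{problem}
List the knots of Family~(3) whose closed monodromy extends over a handlebody, and find ribbon disks for them.
\end{problem}

Here is the plan of the paper. Section~\ref{s:prelim} attaches a pro--2 group to a slice disk and performs the compressions which that group detects, much as in~\cite{CG83}. What is left would be handled by the characteristic submanifold, as in Bonahon's work~\cite{Bo83}, if the disk were fibered. The next two sections supply a substitute. In Section~\ref{s:pa} we use the Dirichlet principle to construct Kleinian groups, and deduce that the pseudo--Anosov pieces of the monodromy come in mirror pairs. In Section~\ref{s:tree} we determine how the pieces and the reducing curves are arranged. In Section~\ref{s:proof} we build the handlebody and deduce the results above.

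\section{Preliminaries}\label{s:prelim}

Throughout, $\bZ_2$ and $\bQ_2$ are the 2--adic integers and numbers, and $\bF_2=\bZ/2$. Let $F$ be a closed oriented surface, possibly disconnected, and $\phi$ an orientation--preserving homeomorphism such that {\em $\phi-1$ is invertible on $H_1(F;\bZ)$}. This condition is inherited by invariant compressions, and by invariant subsurfaces once their boundaries are capped off. It implies that $\phi^{2^j}-1$ is invertible modulo $2$.

\begin{defn}\label{d:filling}
A {\em filling} of $(F,\phi)$ is a compact oriented topological 4--manifold $X$ bounded by the mapping torus of $\phi$, together with a connected infinite cyclic cover $\widetilde X$ bounded by $F\times\bR$, such that:
\begin{itemize}
\item $H_*(\widetilde X;\bF_2)$ is finite;
\item $t-1$ is invertible on $H_1(G;\bF_2)$ and $H_2(G;\bF_2)$, where $G$ is the pro--2 completion of $\pi_1(\widetilde X)$ and $t$ is the deck transformation inducing $\phi$.
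\end{itemize}
\end{defn}

Most of the paper is devoted to the following statement.

\begin{thm}\label{t:filling}
If $(F,\phi)$ has a filling, then $\phi$ extends over a disjoint union of handlebodies.
\end{thm}

Fix a filling. By Nakayama's lemma, for $R=\bF_2$ or $\bZ_2$,
\begin{equation}\label{e:inv}
t^{2^j}\pm1\ \text{is invertible on}\ H_i(G;R)\ \text{and}\ H^i(G;R),\qquad i=1,2.
\end{equation}
Let $\Pi\subset G$ be the image of $\pi_1(\widetilde X)$, and $\widehat F\to F$ the associated $\Pi$--cover. The group $\Ga=\Pi\rtimes\langle t\rangle$ acts on $\widehat F$, with $t$ covering $\phi$. Unless we say otherwise, $U$ denotes a $t$--invariant open normal subgroup of $G$, and a subscript $U$ denotes the associated $G/U$--cover. These subgroups are finitely presented and form a basis at the identity.

We put $\La=\bZ_2[[G]]$. All $\La$--modules are profinite, and homology and cohomology with such coefficients are defined as inverse limits. The homology of any space with a principal $G$--cover maps to that of $G$. If two loops are conjugate in $G$, they can be joined by an annulus over which the $G$--cover extends. We call this a {\em $G$--annulus}.

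\begin{lemma}\label{l:duality}
The class $[F]$ vanishes in $H_2(\widetilde X;\bZ)$. For every $\La$--module $A$ we have $H^i(\widetilde X,F;A)\cong H_{3-i}(\widetilde X;A)$, and the sequence
\[
H^1(G;A)\longrightarrow H^1(F;A)\cong H_1(F;A)\longrightarrow H_1(G;A)
\]
is exact.
\end{lemma}

\begin{proof}
The compactly supported class separating the ends of $\widetilde X$ is dual to a class in $H_3(\widetilde X,F;\bZ)$ with boundary $[F]$. By Milnor's theorem~\cite{Mi68}, cap product with it makes $(\widetilde X,F)$ satisfy 3--dimensional Poincar\'e--Lefschetz duality with coefficients $\bF_2$. A finite $\La$--module is an iterated extension of copies of $\bF_2$, so the five lemma and inverse limits give duality for all $A$. The sequence is then that of the pair $(\widetilde X,F)$, because $\widetilde X$ and $G$ have the same $H_1$ and $H^1$.
\end{proof}

For a finite--dimensional continuous representation $V$ of $G$ over $\bQ_2$, let $L(V)$ be the image of $H^1(G;V)$ in $H^1(F;V)$. By the lemma, $L(V)$ is the annihilator of $L(V^*)$. In particular the image $L_U$ of $H^1(U;\bQ_2)$ in $H^1(F_U;\bQ_2)$ is Lagrangian. It lies in the image of $H^1(\widetilde X_U;\bQ_2)$, which is isotropic. So the two images agree, and {\em $L_U$ is defined over $\bQ$}.

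From now on the order of a curve means its order in $G$, and {\em trivial} means of order one.

\begin{lemma}\label{l:planar}
The components of $\widehat F$ are planar. In proving Theorem~\ref{t:filling} we may assume that $F$ has no sphere components, that no essential simple closed curve is trivial, and that the essential simple closed curves of finite order are pairwise disjoint up to isotopy.
\end{lemma}

\begin{proof}
A loop in $\widehat F$ projects to a loop in $F_U$ which dies in $H_1(U;\bZ_2)$. Two such projections have intersection number zero by Lemma~\ref{l:duality}. For small $U$ this is the intersection number of the loops themselves, so $\widehat F$ is planar.

Let $x$ and $y$ be transverse multicurves which meet, all of whose components have finite order. They lift to separating circles. Following a lift of $x$ in the tree dual to the lifts of $y$, we find an arc $\al$ of $x\setminus y$ with a lift which leaves a circle $\widetilde y$ and returns to it from the same side. The translates of this lift by the stabilizer of $\widetilde y$ are disjoint, so by planarity their pairs of endpoints are unlinked. Hence its endpoints cut off an arc of $\widetilde y$ which embeds in $y$. Together with $\al$, this arc forms a trivial simple closed curve.

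Take for $x$ a maximal system of disjoint, nonparallel, essential trivial curves. Surgery along arcs such as $\al$ shows, by induction on $|x\cap y|$, that every trivial simple curve $y$ lies in the normal closure of $x$. That normal closure is therefore $\phi$--invariant, and $\phi$ extends over the compression body determined by $x$, in which all spheres are filled in. Attaching its mapping torus to $X$ gives a filling of the compressed surface with the same $G$. The compressed surface has no essential trivial simple curve. By the previous paragraph, two of its curves of finite order in minimal position are disjoint.
\end{proof}

We make these assumptions. Choose a $\phi$--invariant multicurve $C$ containing all essential simple curves of finite order, such that the first return map to each component of the complement of an annular neighbourhood of $C$ is periodic or (pseudo--)Anosov. We call these components {\em pieces}. No torus component of $F$ contains a curve of $C$, because $\det(\phi-1)=\pm1$. Each curve $c\subset C$ has a {\em twist number} $n_c\in\bQ$: for sufficiently divisible $m$, the map $\phi^m$ is the identity on the periodic pieces, fixes the boundary prongs of the others, and makes $mn_c$ full twists along $c$.

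By Maskit's planarity theorem~\cite{Ma65}, the group of a planar regular cover of a compact surface is normally generated by powers of simple curves. So the image in $G$ of the group of a piece $S$ is the group of the orbifold obtained by replacing each boundary curve with a cone point of the same order, or with a cusp. Call a pseudo--Anosov piece {\em large} if this orbifold is hyperbolic. A piece which is neither periodic nor large is an Anosov torus, or a {\em pillowcase}, that is, a sphere with four boundary curves of order two.

For a subsurface $S$ let $\bar H(S;V)$ be the image of $H^1(S,\del S;V)$ in $H^1(S;V)$. For a set of pieces we take the direct sum over its members. Let $\bar L(V)$ consist of the restrictions to the pieces of those classes in $L(V)$ which vanish on $C$, and define $\bar L_U$ in the same way. By symplectic reduction, $\bar L(V)$ is the annihilator of $\bar L(V^*)$. Consequently, if ${\rm pr}$ is the projection to any set of pieces, then
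\begin{equation}\label{e:coiso}
({\rm pr}\,\bar L(V^*))^\perp\subset{\rm pr}\,\bar L(V).
\end{equation}

\section{Pseudo--Anosov pieces}\label{s:pa}

Identify $F\setminus C$, piecewise linearly, with a piecewise flat surface of finite conformal type, on which $\phi$ is represented by a map whose first returns are periodic isometries or affine pseudo--Anosov maps. Let $\R\subset\widehat F$ be the preimage of $F\setminus C$. Then $\Pi$ acts conformally on $\R$, and $\Ga$ acts quasiconformally. Let $\E$ be the space of real $L^2$ one--forms on $\R$, with the symplectic form $\int\al\wedge\be$. Our reference for von Neumann dimensions and determinants is~\cite{Lu02}.

\subsection{Uniformization}

Let $Y\supset F$ be a finite simplicial complex over which $F\to\widetilde X$ extends, such that $[F]=0$ in $H_2(Y;\bZ)$. Let $D_Y$ be the space of locally Lipschitz functions on its $\Pi$--cover $\widehat Y$ whose Lipschitz constants on simplices are square--summable, and which are locally constant over some neighbourhood of $C$ in $F$. If $g\in D_Y\otimes\bC$ has Jacobian two--form $J_g$, and $s$ is a bounded continuous function on $\bC$, then
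\begin{equation}\label{e:stokes}
\int_\R s(g)J_g=0.
\end{equation}
Indeed, the integral over the boundary of each 3--simplex vanishes, and the integrals over the 2--simplices are absolutely summable. Let $\cL\subset\E$ be the closure of $\{dg|_\R : g\in D_Y\}$. It is isotropic by~\eqref{e:stokes}.

\begin{lemma}\label{l:lagrangian}
We have $\E=\cL\oplus *\cL$. The space $\cL$ is independent of $Y$ and is $\Ga$--invariant.
\end{lemma}

\begin{proof}
The space $\cL$ consists of closed forms and contains the differentials of compactly supported functions. By the Hodge decomposition it suffices to show that $\cL\cap\cH$ has dimension at least $b/2$, where $\cH$ is the space of harmonic forms and $b=\dim_\Pi\cH$. Here $-b$ is the sum of the Euler characteristics of the hyperbolic orbifolds associated with the pieces. By the Riemann--Hurwitz formula, $\dim\bar L_U/|G/U|\to b/2$ as $U$ decreases to the identity.

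Let $Z(Y)$ be the space of $\ell^2$ one--cocycles on $\widehat Y$ which vanish over the annuli around $C$. Let $r$ be the restriction to the reduced $\ell^2$--cohomology of the lifted pieces. The analogue of $rZ(Y)$ for the cover $Y_U$ is $\bar L_U$, because the image of $H^1(Y_U)$ in $H^1(F_U)$ is isotropic and contains $L_U$. The dimension of $\overline{rZ(Y)}$ is an alternating sum of ranks of matrices over $\bZ\Pi$. By L\"uck's approximation theorem~\cite{Lu94} it equals $b/2$.

The same holds after attaching to $Y$ finitely many 2--cells along loops which are trivial in $\Pi$. Attach cells along all such edge loops, one at a time. The spaces of cocycles decrease, and dimension is continuous under decreasing intersections. So the intersection still has image of dimension $b/2$. Its elements are coboundaries of functions on the vertices, and the linear extensions of these functions lie in $D_Y$. This proves the first assertion.

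The space defined by $Y\cup_FY'$ lies in those defined by $Y$ and by $Y'$. All three are Lagrangian, so they agree. Taking for $Y'$ a translate of $Y$ gives the invariance under $t$.
\end{proof}

The proof also shows that $\overline{rZ(Y)}$ is the closure of the set of classes of forms in $\cL$. The next argument is modelled on the classical construction of slit maps from dipole potentials~\cite{Co50}.

\begin{prop}\label{p:unif}
The components of $\R$ can be grouped into {\em clusters}, permuted by $\Ga$, and each cluster $\Om$ can be embedded conformally in a copy of $\widehat\bC$ as a set of full measure, so that:
\begin{enumerate}
\item each element of $\Ga$ extends from $\Om$ to a quasiconformal homeomorphism of spheres with the same dilatation;
\item $\cL$ is the closed span of the forms $d\Phi|_\Om$, extended by zero, where $\Om$ is a cluster and $\Phi$ is a smooth function on its sphere.
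\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{l:lagrangian}, each $L^2$ form of type $(0,1)$ is the $(0,1)$--part of a unique element of $\cL_\bC$. Let $z$ be a coordinate on a disk $B$ centred at a flat point $p\in\R$, and let $h$ be a cutoff function supported in $B$ and equal to $1$ near $p$. There is a unique $\al\in\cL_\bC$ such that $\eta_p=d(h/z)+\al$ is meromorphic. Let $\Om_p$ be the union of the components on which $\eta_p$ is not identically zero.

Choose $g_n\in D_Y\otimes\bC$ with $dg_n\to\al$. After adding constants and compactly supported functions, we may assume that on $B$ each $g_n$ equals a fixed primitive of $\al$. Put $f_n=h/z+g_n$. The maps $f_n|_B$ and $g_n|_B$ together form a map $S^2\to\widehat\bC$ of degree one. So~\eqref{e:stokes} gives $\int s(f_n)J_{f_n}=\int_\bC s$ for compactly supported $s$. Let $|\eta_p|^2$ be the area form of $\eta_p$. Since $J_{f_n}-|\eta_p|^2\to0$ in $L^1$,
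\begin{equation}\label{e:degree}
\int_\R s(f_n)|\eta_p|^2-\int_\bC s\longrightarrow0,\qquad\text{uniformly for}\ 0\leq s\leq1.
\end{equation}
Pass to a subsequence such that, on each component, $f_n-c_n$ converges almost everywhere to a primitive of $\eta_p$, for constants $c_n$ which are zero or tend to infinity. If $c_n\to\infty$, apply~\eqref{e:degree} to $s(\,\cdot-c_n)$. For large $n$ the disk $B$ alone contributes at least $\int s$, so $\eta_p$ vanishes on the component in question. Thus $f_n$ converges on $\Om_p$ to a meromorphic function $f$ with $\int_{\Om_p}s(f)|\eta_p|^2=\int_\bC s$. Almost every point has exactly one preimage under $f$. Since $f$ is open, it is injective.

Let $\Phi$ be smooth on $\widehat\bC$. Then $\Phi\circ f_n$ differs from $\Phi\circ g_n$ by a compactly supported function. In the limit we find that $d(\Phi\circ f)$, extended by zero, lies in $\cL_\bC$. If $q\in\Om_p\setminus\{p\}$, then $1/(f-f(q))$ is the sum of such a function $\Phi\circ f$ and a function supported near $q$. By uniqueness, its differential is a multiple of $\eta_q$. So $\Om_q=\Om_p$, and the two embeddings differ by a M\"obius map. The sets $\Om_p$ are the clusters. The span in (2) lies in $\cL$, and it is Lagrangian by the Hodge decomposition on the sphere. This proves (2).

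Let $\ga\in\Ga$. Let $w$ be a quasiconformal homeomorphism of $\widehat\bC$ with the same Beltrami coefficient as $\ga\circ f^{-1}$. Then $f'=w\circ f\circ\ga^{-1}$ embeds $\ga\Om_p$ conformally. For smooth $\Phi$ we have $\Phi\circ w\in W^{1,2}$, so $d(\Phi\circ f')\in\cL_\bC$ by (2) and the invariance of $\cL$. The uniqueness argument just given shows that $\ga\Om_p$ is a cluster and that $f'$ is its embedding, up to a M\"obius map. This proves (1).
\end{proof}

The embeddings extend over the punctures which correspond to curves of finite order, and we fill these in. A component $\Om_1$ over a large piece then becomes a disk. Its stabilizer $P\subset\Pi$ acts on the sphere of its cluster $\Om$ as a Kleinian group. Choose $U_0$ so that $P'=P\cap U_0$ is torsion--free, and put $\Pi'=\Pi\cap U_0$. Let $T\in\Ga$ preserve $\Om_1$ and cover a nonzero power of $\phi$ which preserves every piece. It normalizes $P'$ and induces a pseudo--Anosov map $\psi$ of $\Om_1/P'$.

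\subsection{Mirror pairs}

\begin{lemma}\label{l:qf}
The group $P'$ is quasi--Fuchsian, and $\Om_1$ is a component of its ordinary set.
\end{lemma}

\begin{proof}
Since $\Om_1$ is a disk and $\Om_1/P'$ has finite type, $\Om_1$ is an invariant component of the ordinary set. Accidental parabolics would determine a $\psi$--invariant multicurve. So $P'$ is quasi--Fuchsian or totally degenerate~\cite{Ma70}. Suppose it is totally degenerate.

The ending lamination~\cite{Bo86} is $\psi$--invariant, because $T$ is quasiconformal. It therefore supports one of the two projectively invariant measured laminations of $\psi$, and that lamination has length zero. Replacing $T$ by $T^{-1}$ if necessary, we may assume that $\psi$ contracts the other one. Both then have bounded length in the representations $a\mapsto a_k:=T^kaT^{-k}$ of $P'$, for $k\geq0$. Thurston's double limit theorem says that surface groups in which two binding measured laminations have bounded length form a precompact set up to conjugacy~\cite[\S6]{Th86}. So there are points $o_k\in\mathbb H^3$ such that $d(o_k,a_ko_k)$ is bounded in $k$, for each $a\in P'$.

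Let $E$ be the reduced cohomology $H^1(P';\ell^2\Pi')$, that is, the $\ell^2$--cohomology of $\Pi'\Om_1$. Let $L\subset E$ be the closure of the set of classes of forms in $\cL$. The element $T$ acts on $E$ and $L$ by pull--back. Say that the powers of an operator are {\em bounded in measure} if the spectral projection of $|T^k|$ for $(R,\infty)$ has dimension tending to zero as $R\to\infty$, uniformly in $k\geq0$.

{\em First step: the powers of $T$ on $L$, and those of $T^{-1}$ on $E/L$, are bounded in measure.}
Use the ball model with centre $o$, and let $x$ range over the stabilizer of $\Om$ in $\Pi'$. Take a round disk $B\subset\Om_1$ with disjoint translates and with centre $z_0$. The visual measure of $x^{-1}B$ from a point $y$ is at least a constant times $e^{-2d(o,xy)}$. Hence
\begin{equation}\label{e:series}
\sup_{y\in\mathbb H^3}\ \sum_xe^{-2d(o,xy)}<\infty.
\end{equation}
By Proposition~\ref{p:unif}(2), $L$ is generated by the classes $\xi$ of the coboundaries of the functions $x\mapsto\Phi(xz_0)$. Extend $\Phi$ to a Lipschitz function on the closed ball. Since $z_0$ is an ordinary point, $|xz_0-xo_k|=O(e^{-d(o,xo)})$ for each fixed $k$. By~\eqref{e:series}, the function $x\mapsto\Phi(xo_k)$ gives the same class $\xi$. Summing over generators $a$ of $P'$, we obtain
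\[
\|T^k\xi\|^2\leq{\rm const}\sum_a\sum_x|\Phi(xa_ko_k)-\Phi(xo_k)|^2\leq{\rm const}\sum_xe^{-2d(o,xo_k)}.
\]
Thus a dense set of vectors in $L$ has bounded forward orbits. This gives boundedness in measure on $L$.

That property passes to submodules and along weak isomorphisms. The space $\cH'$ of $L^2$ harmonic forms on $\Pi'\Om_1$ is weakly isomorphic to $E$. The closure $L'$ of the projection of $\cL$ to $\cH'$ is coisotropic by Lemma~\ref{l:lagrangian}. So $\cH'/L'$ is dual to an invariant submodule of $L'$, and the assertion about $E/L$ follows.

{\em Second step: $|T|$ has Fuglede--Kadison determinant $1$ on $E$ and on $L$.}
In the finite covers given by $U\subset U_0$, the spaces $E$ and $L$ correspond to the first cohomology and to the projection of $\bar L_U$. These are rational subspaces invariant under a homeomorphism, so $T$ has determinant $\pm1$ on them. Represent classes by harmonic cochains, and pass to the tracial ultraproduct over $U$. By L\"uck's theorem, as in Lemma~\ref{l:lagrangian}, the kernels and images which define these subspaces have the expected dimensions in the limit. So their orthogonal projections converge to those onto $E$ and $L$. The spectra of $|T|$ stay in a compact subset of $(0,\infty)$, and hence the normalized traces of $\log|T|$ converge too.

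{\em Third step.}
Take Fuglede--Kadison determinants over $\Pi'\rtimes\langle T\rangle$. For $|\zeta|=1$, the substitution $T\mapsto\zeta T$ comes from a trace--preserving automorphism. Hence
\[
k\log\det(1-T)=\log\det(1-T^k)\leq\tr\log(1+|T^k|).
\]
If the powers of $T$ are bounded in measure, the right side is $o(k)$. So $\det(1-T)\leq1$ on $L$. By the second step, $\det(1-T)=\det(1-T^{-1})\leq1$ on $E/L$. Therefore $\det(1-T)\leq1$ on $E$. On the other hand, $-\log\det(1-T)$ on $E$ is the $L^2$--torsion of the mapping torus of $\psi$~\cite[Chapter~3]{Lu02}. This manifold is hyperbolic, so its $L^2$--torsion is $-{\rm vol}/6\pi<0$~\cite{LS99}. This is a contradiction.
\end{proof}

The next proof is a version of the contraction property of Thurston's skinning map.

\begin{prop}\label{p:tau}
The union of the large pieces has a free, orientation--reversing involution $\tau$ which commutes with $\phi$ and lifts to an involution of its $\Pi$--cover commuting with $\Ga$.
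\end{prop}

\begin{proof}
Consider a cluster $\Om$ containing a component over a large piece. No component of $\Om$ is a plane, since a plane would have full measure. Choose $\Om_1\subset\Om$ so that the stretch factor $\lambda$ of $T$ is as large as possible. Then $T$ is $\lambda^2$--quasiconformal on the sphere. Let $\Om^-$ be the second component of the ordinary set of $P'$. On $\Om^-/P'$ the map $T$ lies in a pseudo--Anosov class with stretch factor $\lambda$, and has the least dilatation possible in that class. So it is itself a pseudo--Anosov homeomorphism~\cite{Be78}.

The other components of $\Om$ fill $\Om^-$ up to measure zero. Their images in $\Om^-/P'$ are disjoint open sets permuted by a topologically mixing map, so there is only one image. Being open and invariant, it contains a regular periodic point together with its stable and unstable leaves. The preimage of the union of these leaves is connected and dense in $\Om^-$. Therefore $\Om$ has exactly one further component $\Om_2$. Its stabilizer is $P$, and $\Om_2=\Om^-$ because its quotient has finite type. It lies over a large piece.

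Isotopic pseudo--Anosov maps are conjugate by a unique homeomorphism isotopic to the identity~\cite[Expos\'e~12]{FLP79}. So there is a unique homeomorphism $\Om_1\to\Om_2$ commuting with a subgroup of finite index in $P'\rtimes\langle T\rangle$, and it reverses orientation. By uniqueness, these maps form an involution commuting with $\Ga$. It preserves elliptic fixed points and cusps, so it descends to the large pieces. There its fixed set is a $\phi$--invariant system of essential curves and arcs, and is therefore empty.
\end{proof}

\section{Tree analysis}\label{s:tree}

Fix $\theta=\phi^{2^k}$ such that all $\theta$--orbits of pieces and of oriented curves of $C$ have odd size. We also write $\theta$ for $t^{2^k}$. Let $\T$ be the quotient by $\theta$ of the graph dual to $C$. It is a forest, because $\theta-1$ is invertible on $H_1(F;\bF_2)$, and $\phi$ acts on it through a cyclic 2--group. We identify a vertex with the union of its pieces.

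For an oriented edge $e$, let $F_e$ be the subsurface corresponding to the branch of $\T$ at the tail of $e$, and let $1_e$ be the indicator function of its vertices. The boundary of $F_e$ consists of an odd number $m_e$ of curves. Call an edge, or any of its curves, {\em loose} if some positive power of such a curve is conjugate in $G$ to its inverse. Otherwise call it {\em tight}. Tight curves have infinite order. Two oriented tight edges $e,e'$ are in the same {\em class} if some component of $\del F_e$ is conjugate in $G$ to some component of $\del F_{e'}$. A class never contains both orientations of an edge, because $m_e$ is odd.

\subsection{Blocks and joints}

A function $a$ on the vertices of $\T$ is {\em admissible} if multiplication by $a$ preserves $\bar L_U$ for every $U$. Since $\bar L_U$ is Lagrangian, this means that $\om_a=\sum a(v)\om_v$ vanishes on $\bar L_U$, where $\om_v$ is the cup product form over $v$. The admissible functions form an algebra. So they are the functions constant on the parts of a partition of the vertices, and we call these parts {\em blocks}.

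\begin{lemma}\label{l:admissible}
The following functions are admissible: the indicator of a component of $\T$; the function $1_e$, for $e$ loose; the function $1_e/m_e-1_{e'}/m_{e'}$, for $e$ and $e'$ in the same class.
\end{lemma}

\begin{proof}
In each case a nonzero multiple of the chain $\sum a(v)[v]$ can be completed to a cycle by $G$--annuli. Consider the classes in $H^1(U;\bQ_2)$ which vanish on $C_U$. By transfer and cup product, $H_2(G;\bZ_2)$ maps $t$--equivariantly to the skew forms on this space. Our cycle maps to a nonzero multiple of $\om_a$. That form is $\theta$--invariant, while $\theta-1$ is invertible on the image by~\eqref{e:inv}. So it is zero.
\end{proof}

It follows that {\em there are no Anosov tori}. Indeed, a $\theta$--orbit of $d$ such tori would carry an invariant rational Lagrangian, of odd dimension $d$, on which $\theta^d$ has irreducible quadratic minimal polynomial.

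\begin{lemma}\label{l:pairing}
Among the boundary curves of the pieces of a block, each conjugacy class of $G$ occurs as often as its inverse.
\end{lemma}

\begin{proof}
We use the standard cotangent argument; compare~\cite{EE82}. Cap off the boundaries of the pieces of $F_U$ which lie over the block. The group $Q=G/U$ acts on the result and preserves a rational Lagrangian. By the $G$--signature theorem~\cite{AS68}, the rotation angles $\vartheta$ at the fixed points of any $g\neq1$ satisfy $\sum\cot(\vartheta/2)=0$. The numbers $\cot(\pi j/n)$, with $0<j<n/2$ and $j$ prime to $n$, are linearly independent over $\bQ$~\cite{Ch70}. So an element $g$ of order $n$ has equally many fixed points with angles $2\pi/n$ and $-2\pi/n$.

Let $o(c)$ be the order in $Q$ of a boundary curve $c$. The number of fixed points of the first kind is the order of the centralizer of $g$, multiplied by the sum of $1/o(c)$ over the curves for which $c^{o(c)/n}$ is conjugate to $g$. Downward induction on $n$ proves the statement in $Q$. Now take $U$ small.
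\end{proof}

\begin{prop}\label{p:classes}
The edges $e_1,\ldots,e_r$ of a class $\ka$ lie in this order on a path, are coherently oriented, and have equal $m_{e_i}$. The head of $e_i$ and the tail of $e_{i+1}$ lie in the same block, for each $i$ modulo $r$. The path between two vertices of a block contains no loose edge, and contains all or none of the edges of $\ka$.
\end{prop}

\begin{proof}
Let $u,u'$ lie in one block. By Lemma~\ref{l:admissible} they are joined by a path with no loose edge, and $(1_e(u)-1_e(u'))/m_e$ is independent of $e\in\ka$. So if the path crosses one edge of $\ka$, it crosses them all in the same direction, and the numbers $m_e$ agree.

By Lemma~\ref{l:pairing}, for each $e\in\ka$ there is $e'\in\ka$ whose tail is in the block of the head of $e$. Iterate until an edge repeats. We get a closed path made of edges of $\ka$, traversed forwards, and of paths whose ends lie in a common block. Since $\T$ is a forest, one of the latter paths crosses an edge of $\ka$. This proves the first assertion. The last assertion then forces $e_i'=e_{i+1}$.
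\end{proof}

We call the pair of half--edges formed by the head of $e_i$ and the tail of $e_{i+1}$ a {\em joint}. It is {\em short} if $i<r$, and {\em long} if $i=r$. We use the same terms for the reversed class. By Proposition~\ref{p:classes}, distinct joints of a class lie in distinct blocks. Moreover, the path between two vertices of a block is a concatenation of paths running between the two halves of a long joint. So {\em each block is connected by its long joints}.

The {\em depth} of a block is the number of classes $\ka$ for which it lies in a component of $\T\setminus\ka$ between two consecutive edges. If a block $\be$ lies in such a component, so does every path between two of its vertices, and so does every block meeting that path. Therefore:
\begin{equation}\label{e:depth}
\begin{minipage}{0.85\textwidth}
if a path between two vertices of $\be$ contains an edge of $\ka$, then every block containing a short joint of $\ka$ is deeper than $\be$.
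\end{minipage}
\end{equation}

\subsection{Twist numbers}

The growth of signature defects under powers of Dehn twists was studied in~\cite{CHH12}. We use it as follows.

\begin{lemma}\label{l:twist}
The sum of the twist numbers of the curves of a class is zero.
\end{lemma}

\begin{proof}
Call an element of $G$ {\em real} if it is conjugate to its inverse. The real elements form a closed set. Let $f$ be a class function on $Q=G/U$ which vanishes on their images. It is a linear combination of characters, with $f(1)=0$. Let $\rho_f$ be the corresponding combination of signature defects of closed 3--manifolds with a $Q$--cover.

For sufficiently divisible $m$, the $m$--fold cyclic cover $X_m$ of $X$ has the $Q$--cover $\widetilde X_U/t^m$. Since $H_*(\widetilde X_U;\bF_2)$ is finite, $H_*(\widetilde X_U;\bQ)$ is finite--dimensional. So the Betti numbers of these covers are bounded, and $\rho_f(\del X_m)=O(1)$.

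By Wall's formula~\cite{Wa69}, replacing a submanifold $N$ of a closed 3--manifold by $N'$ changes $\rho_f$ by $\rho_f(N'\cup-N)$, up to an error bounded in terms of $f$ and $\del N$. In $\del X_m$, replace the mapping torus of each non--periodic piece $S$ by $S\times S^1$. The contributions of the large pieces add up to zero, by Proposition~\ref{p:tau}. A pillowcase contributes zero, because every element of its group is real.

We are left with the mapping torus of a multitwist. It is obtained from $F\times S^1$ by regluing a solid torus for each curve $c$, and the old and new solid tori form a lens space $L(mn_c,1)$. For a character sending $c$ to $e^{2\pi is}$, $0\leq s<1$, its signature defect is $2mn_cs(1-s)+O(1)$, up to a universal sign~\cite{CG78}. Now
\[
s(1-s)=\frac16-\sum_{j\neq0}\frac{e^{2\pi ijs}}{2\pi^2j^2}.
\]
Dividing by $m$ and letting $m\to\infty$, we get $\sum_cn_c\sum_{j\neq0}j^{-2}f(c^j)=0$. Powers of real elements are real, so the same identity holds for $g\mapsto f(g^l)$. Multiply it by $\mu(l)/l^2$, where $\mu$ is the M\"obius function, and sum over $l\geq1$. The result is
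\[
\sum_cn_c\bigl(f(c)+f(c^{-1})\bigr)=0.
\]
Finally take $U$ small, and let $f$ be the indicator of the conjugacy classes of the curves in the given class.
\end{proof}

\subsection{Large blocks}

\begin{lemma}\label{l:large}
Let $v$ be a vertex made of large pieces. Then $\tau v\neq v$, and $\{v,\tau v\}$ is a block. The involution $\tau$ exchanges the two halves of each of its joints, and exactly one of these joints is long.
\end{lemma}

\begin{proof}
Suppose $\tau v=v$. An involution commuting with $\theta$ acts trivially on any odd orbit which it preserves. So $\tau$ preserves each piece of $v$. It preserves no boundary circle, hence no half--edge. Let $Y$ be the union of $F$ and the mapping cylinder of $v\to\Si=v/\tau$. The $G$--cover and the action of $\theta$ extend over $Y$. Adding to $\Si$ the branch behind one half--edge from each $\tau$--orbit, we obtain a $\theta$--invariant mod $2$ cycle $Z$. By~\eqref{e:inv} it vanishes in $H_2(G;\bF_2)$.

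Let $x\subset\Si$ be a one--sided simple curve. Let $\delta\in H^1(Y;\bF_2)$ be dual to the M\"obius band over $x$, so that $\delta^2[Z]=1$. Choose $U$ so that the group of each piece of $v$ has nonabelian image in $G/U$. Let $U'=\langle x\rangle U$, and let $Y'\to Y$ be the associated cover. The M\"obius band lifts, and its lift has a dual class $\delta'$. Its boundary dies in $H_1(U';\bF_2)$. By Lemma~\ref{l:duality}, some $\xi\in H^1(U';\bF_2)$ agrees with $\delta'$ over $F$. So on $Y'$ the class $\xi-\delta'$ is a sum of Thom classes of interval bundles over components of the preimage of $\Si$. Each of these components has even degree over its image, so the Thom classes have zero transfer. Hence $\delta$ is the restriction of the transfer of $\xi$ to $G$. This gives $\delta^2[Z]=0$, a contradiction.

The components of an element of $\bar L_U$ over $v$ and over $\tau v$ correspond under $\tau$. If $v$ and $\tau v$ were in different blocks, these components would always vanish. This contradicts~\eqref{e:coiso}, because $\bar H(v_U)\neq0$ for small $U$. If a tight edge $e$ has its tail at $v$, then $\tau e$ is in the same class and has its head at $\tau v$. So these half--edges form a joint. As the block is connected by its long joints, it equals $\{v,\tau v\}$. The only long joint is the one at the ends of the path from $v$ to $\tau v$.
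\end{proof}

\subsection{Flipped blocks}\label{ss:flipped}

What we have proved so far does not control the action of $\phi$ on $\T$ when it exchanges mirror pieces. This subsection deals with that case.

Call a large block $w=\{v,\tau v\}$ {\em flipped} if some power $g$ of $\phi$ exchanges its vertices. Call a joint {\em folded} if some power of $\phi$ exchanges its halves. Let $w$ be flipped, let $\ga_w$ be the path from $v$ to $\tau v$, and let $W$ be the union of the $\phi$--translates of $w$. The element $g$ reverses $\ga_w$ and all its translates. Since the subgroups of a cyclic 2--group are nested, each oriented edge of these paths has stabilizer $\langle g^2\rangle$. All vertices of $W$ are at the same distance from the fixed set of $g$. So the branches at $v$ which do not contain $\ga_w$ are disjoint from $W$. Let $F_W$ be the union of the components of $F\setminus W$ adjacent to the long joints of $W$. By Proposition~\ref{p:classes}, its vertices form a union of blocks.

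There is a unique $\theta$--invariant class $\chi_w\in H^1(F\setminus w;\bF_2)$ which is nonzero exactly on those boundary curves which form the long joint. Indeed, each component has an even number of such curves, and $\theta-1$ is invertible on the mod $2$ cohomology of the capped surface. Let $\chi_W\in H^1(F\setminus W;\bF_2)$ be the sum of the classes $\chi_w$ over the blocks of $W$. It vanishes outside $F_W$. Call a curve {\em $W$--odd} or {\em $W$--even} according to the value of $\chi_W$ on it. A curve of $C$ is $W$--odd precisely when its edge lies on an odd number of the paths $\ga_w$. So loose curves are $W$--even, and all curves of a class have the same parity.

\begin{lemma}\label{l:unique}
If a block $\be$ contains a folded, $W$--odd short joint $J$, then every $W$--odd short joint of $\be$ is a $\phi$--translate of $J$.
\end{lemma}

\begin{proof}
Let $J$ lie on $\ga_w$, and let $J'$ be a short joint of $\be$ lying on $\ga_{w'}$. By the description of the stabilizers, $g$ exchanges the halves of $J$, so it preserves $\be$. By~\eqref{e:depth}, the path $\ga_{w'}$ contains at most one short joint of $\be$. Hence $gJ'=J'$. Translate $\ga_{w'}$ to $\ga_w$. Then $J$ and the image of $J'$ are both symmetric about the midpoint of $\ga_w$. If they differ, one lies between the halves of the other. This contradicts~\eqref{e:depth}, because their blocks have the same depth.
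\end{proof}

The class $\chi_W$ does not come from $G$. Our next task is to construct a $\La$--module which carries it. The construction also applies when $W$ is replaced by one block $w$, and $t$ by a power $t^{2^j}$ which flips $w$.

Let $S$ be the union of one vertex from each block of $W$, and put $\D=H^1(S;\La)$. Identifying $\D$ with the $\tau$--anti--invariant part of $H^1(W;\La)$ gives an action of $t$ on it. The group of a large piece is not virtually abelian. So it has only infinite orbits on $G/\overline{\langle c\rangle}$ for every $c\in G$, and it fixes no nonzero measure on this set with values in $\bZ_2$ or $\bF_2$. Taking $c=1$, we see that the cochains of a spine of $S$ give a free resolution
\[
0\longrightarrow C^0\longrightarrow C^1\longrightarrow\D\longrightarrow0,
\]
and that $\D$ is torsion--free. If $c$ has infinite order, the snake lemma applied to $c-1$ shows that $c$ fixes no nonzero element of $\D$.

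We have $H_1(S;A)=\Hom_\La(\D,A)$, so the identity of $\D$ is a class $\iota\in H_1(S;\D)$. Its components map to the standard basis of $H_1(G;\D)=H^0(S;\bZ_2)$. The class $\iota-\tau\iota$ is $t$--invariant and dies in $H_1(G;\D)$. By Lemma~\ref{l:duality} its dual extends to a class $\De\in H^1(G;\D)$.

This class need not be $t$--invariant, so we enlarge $\D$. Let $N$ be the kernel of $H^1(G;\La)\to H^1(F;\La)$, and put $\M=\D\times\La^N$. The class $\De$ and the tautological class in $H^1(G;\La^N)$ define an extension
\[
0\longrightarrow\M\longrightarrow\A\stackrel{\epsilon}{\longrightarrow}\bZ_2\longrightarrow0.
\]
The class $t\De-\De$ vanishes on $F$, and $H^2(\widetilde X,F;\La)\cong H_1(G;\La)=0$. So it lifts to $H^1(\widetilde X,F;C^1)$, and is the image of the tautological class under some map $\La^N\to\D$. Composing the obvious action of $t$ on $\M$ with the corresponding shear, we obtain an action which extends to $\A$.

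The module $\M$ is torsion--free of projective dimension at most one. Hence the kernel of $\epsilon^{\otimes n}$, on the completed tensor power, also has projective dimension at most one, and
\begin{equation}\label{e:injective}
H_2(G;\A^{\otimes n})\longrightarrow H_2(G;\bZ_2)\quad\text{is injective for all}\ n.
\end{equation}
On $F$ the extension class is supported in $W$. So $\epsilon^{-1}(1)$ has a flat section $p$ over $F\setminus W$. A tight curve fixes no nonzero element of $\M$. Therefore $p$ is unique, and hence $t$--invariant, over $F_W$. For the same reason it extends over every $G$--annulus between tight curves of $F_W$.

Let $\nu\in\Ext^1_\La(\M,R)=\Hom(H^0(S;\bZ_2),R)$ be the sum of the coordinates. It is $t$--invariant if $R=\bF_2$. When $W$ is one block, it is also invariant for $R=\bZ_2$ with $t$ acting by $-1$. In both cases, \eqref{e:inv} and the exact sequence
\begin{equation}\label{e:ext}
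H^1(G;R)\longrightarrow\Ext^1_\La(\A,R)\longrightarrow\Ext^1_\La(\M,R)\longrightarrow H^2(G;R)
\end{equation}
show that $\nu$ has an invariant lift. We get an extension $0\to Rz\to\A'\to\A\to0$ on which $t$ acts.

The preimage of $p$ in $\A'$ is a principal $R$--bundle over $F\setminus W$. {\em Over $F_W$ its class reduces to $\chi_W$ modulo $2$.} Indeed, for a piece $S_i$ of $W$, the cycle $\del S_i\otimes p$ is homologous to plus or minus the corresponding component of $\iota$. So the holonomies around the boundary of $S_i$ add up to $\pm1$. Sum over the pieces of a vertex. The boundaries of the branches which miss $W$ contribute zero, so the curves of the long joint have odd holonomy.

Let $\bQ_W$ be the rank one local system defined by $\chi_W$.

\begin{prop}\label{p:twisted}
There is a lift of $\phi$ to the double cover of $F\setminus W$ defined by $\chi_W$ such that, for every $\phi$--orbit $\be$ of blocks other than $W$, the space $\bar H(\be;\bQ_W)$ has an invariant Lagrangian.
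\end{prop}

\begin{proof}
Outside $F_W$ we use the trivial lift and $\bar L_G$. We turn to $F_W$.

Let $\M_0$ be a quotient of $\M$, free of finite rank over $\bZ_2$, on which $U$ acts trivially. The module $\M$ is the inverse limit of such quotients. After choosing an origin, identify $\M_0$ with the corresponding quotient of $\epsilon^{-1}(1)$. Then $U$ acts on the latter by translations, through a homomorphism $x\colon U\to\M_0$. A character $\psi\colon\M_0\to\bZ_2^\times$ gives a character $\psi\circ x$ of $U$, whose local system is trivialized over $(F_W)_U$ by $\psi(p)$. Let
\[
L_\psi\subset\bigoplus_{v\subset F_W}\bar H(v_U;\bQ_2)
\]
be the projection of $\bar L$ for this local system. We claim that {\em $L_\psi$ is Lagrangian and independent of $\psi$}.

Close up $F_W$ with the $G$--annuli given by $\tau$. The resulting surface $Z$ is $\theta$--invariant, so $[Z]=0$ in $H_2(G;\bZ_2)$. By~\eqref{e:injective}, $[Z\otimes p^{\otimes n}]=0$ for every $n$. Let $O=\bZ_2[[\M_0]]\otimes\bQ$, a Noetherian domain with augmentation ideal $I$. The module $O/I^{n+1}$ is dual to the polynomials of degree at most $n$ on $\M_0$. So there is a $U$--map $\A^{\otimes n}\to O/I^{n+1}$ taking $p^{\otimes n}$ to the point mass $[p]$. Thus the cycle $Z_U\otimes[p]$ bounds modulo every power of $I$. Since $U$ is finitely presented, Krull's intersection theorem applies to its 2--chains modulo boundaries. It shows that the class of this cycle in $H_2(U;O)$ is killed by some $f\neq0$.

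Consequently $L_\psi$ is orthogonal to $L_{\psi'}$ whenever $f$ does not vanish at $(\psi\psi')^{-1}$. For fixed $\psi$, this holds on a dense open set of characters $\psi'$. For generic $\psi'$, the spaces $L_{\psi^{-1}}$ and $L_{\psi'^{-1}}$ are orthogonal as well. By~\eqref{e:coiso}, $\dim L_\psi+\dim L_{\psi^{-1}}$ is at least the dimension of the ambient space, and likewise for $\psi'$. Hence $L_\psi=L_{\psi'}^\perp$ for generic $\psi'$, which proves the claim.

Let $\bB$ be the set of elements of augmentation $1$ in $\A'/2\A'$, for $R=\bF_2$. It is the inverse limit of finite $G$--sets $\bB_0$, each a double cover of some $\M_0/2\M_0$. Let $V_0$ be the space of functions on $\bB_0$ which are odd under the covering involution. Over $F_W$, evaluation at $p$ exhibits $\bQ_W$ as an orthogonal summand of $V_0$. So the image $L_0$ of $\bar L(V_0)$ in $\bigoplus_{v\subset F_W}\bar H(v;\bQ_W)$ is coisotropic. It is rational and splits over the blocks, because $\bar L_U$ has these properties.

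Take $U$ acting trivially on $\bB_0$ and $\M_0$. If $\psi^2=1$, then $\psi\circ x=1$ and $L_\psi=\psi(p)L_1$. By the claim, the Lagrangian $L_1$ therefore splits according to the value of $p$ in $\M_0/2\M_0$. On the part of $(F_W)_U$ where $p$ has a given value, the pull--back of an element of $L_0$ is the restriction of an element of $L_1$. So $L_0$ is isotropic, hence Lagrangian. The spaces $L_0$ increase with $\bB_0$, so they all coincide. Since $t$ acts on $\bB$ and preserves $p$, this common Lagrangian is invariant.
\end{proof}

\begin{prop}\label{p:poles}
Consider a short joint in $F_W$, and let $\phi^m$ be the first return map of its oriented curves. Suppose that $\phi^m$ flips the blocks of $W$, so that these curves are $W$--even. Then the $m$--th power of a lift of $\phi$ either preserves the two sheets of the double cover over both halves of the joint, or exchanges them over both.
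\end{prop}

\begin{proof}
Let the joint consist of the head of $e$ and the tail of $e'$. Replace $\phi$ and $t$ by their $2^j$--th powers, where $2^j$ exactly divides $m$. The discrepancy between the two halves is independent of the lift and is additive in the double cover. So, if the statement fails, it fails for a single class $\chi_w$. The path $\ga_w$ contains neither $e$ nor $e'$. It must lie in the component between them, since otherwise $\chi_w$ is trivial there. We use the modules associated with $w$, with $R=\bZ_2$ and $tz=-z$.

Let $A$ be the branch at the tail of $e$ and $A'$ the branch at the head of $e'$. Both lie in $F_w$. Neither has a nonzero $\theta$--invariant class in $H^1$, so our $\bZ_2$--bundle is trivial over them. Each has an odd number of components, and the first return map acts on the flat sections over a component as a reflection $u\mapsto a-u$. So there are unique $t$--invariant flat lifts $q$ and $q'$ of $p$ over $A$ and $A'$, with values in $\A'\otimes\bQ$. By our assumption, exactly one of them is integral.

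Choose a $G$--annulus from $\del A$ to $\del A'$. It carries $q$ to $q'+\ell z$ with $\ell\in\frac12+\bZ_2$. In particular $\ell\neq0$. Using its $\theta$--translates, and then applying $t$, we obtain two cycles
\[
Z_\pm=A\otimes q+A'\otimes(q'\pm\ell z)+(\text{chains on $G$--annuli}).
\]
By~\eqref{e:inv} and~\eqref{e:injective}, $H_2(G;\A')$ is finitely generated and $\theta-1$ is invertible on it. So it is killed by $f(\theta)$ for some $f\in\bZ_2[x]$ with $f(1)=1$. Applying $f(\theta)$ changes only the annuli. We may therefore assume that $Z_\pm$ are rationally null--homologous.

We claim that $\A'$ maps to a finite--dimensional representation $B$ with a $G$--invariant skew form $\Theta$ such that $\Theta(z,a)=\epsilon(a)$ for $a\in\A'$. Take $U$ with $\bar H(S_U)\neq0$, and map $\M$ to $\M_0=H^1(S_U;\bQ_2)$. Pull back the cup product by an invariant projection $\M_0\to\bar H(S_U)$, obtaining a skew form $\om_0$. Consider $\om_0(\De,\cdot)\in H^1(G;\M_0^*)$. Since $\De$ is dual to $\iota$ on $S$, its value on the component of $\iota$ in a piece $S_i$ is $\pm\dim\bar H((S_i)_U)/|G/U|$. This is nonzero and independent of $i$. After rescaling $\om_0$, the class pulls back to $\nu$. Compare~\eqref{e:ext} with the analogous sequence for $\M_0$, which has the same outer terms. We find that $\A'$ maps to a module $B=\bQ_2z\oplus\M_0\oplus\bQ_2p_0$ with action
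\[
g\cdot u=gu+\om_0(\De(g),gu)z\quad(u\in\M_0),\qquad g\cdot p_0\in p_0+\De(g)+\bQ_2z.
\]
Let $\Theta$ be the orthogonal sum of $\om_0$ and the skew form with $\Theta(z,p_0)=1$. The formulas show that it is invariant, proving the claim.

Now let $U$ be arbitrary, and let $\xi,\xi'\in H^1(U;\bQ_2)$ vanish on $C_U$. Cap the preimage of $Z_+$ with $\xi$, and that of $Z_-$ with $\xi'$. The annuli contribute only cycles carried by $C_U$. We obtain two classes in $H_1(F_U;B)$ which die in $H_1(U;B)$. By Lemma~\ref{l:duality}, their $\Theta$--intersection number vanishes:
\[
0=\om_A(\xi,\xi')\,\Theta(q,q)+\om_{A'}(\xi,\xi')\,\Theta(q'+\ell z,q'-\ell z)=2\ell\,\om_{A'}(\xi,\xi').
\]
So the indicator of $A'$ is admissible. But the long joint of the class of $e$ lies in one block and has exactly one half in $A'$. This is a contradiction.
\end{proof}

\section{The proof of Theorem~\ref{t:main}}\label{s:proof}

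We first prove Theorem~\ref{t:filling}, by compressing the blocks one at a time. The results of the introduction will follow quickly.

\begin{proof}[Proof of Theorem~\ref{t:filling}]
In this proof, blocks, joints and classes are replaced by their $\phi$--orbits. A {\em side} is a $\phi$--orbit of boundary circles of pieces. Thus a joint is a pair of sides with the same number of circles, or a single side if it is folded. A class with a folded joint is reversed by a power of $\phi$, so its long joint is folded too.

We begin by compressing all loose curves, and all curves of those classes which have a folded joint and are $W$--even for every flipped $W$. We fill in spheres with balls whenever they appear. This disposes of the pillowcases. The long joint of a large block survives: if it is folded, the block is flipped, and the joint is odd for that block. Modulo $\phi$, each block is still connected by its long joints. The double covers extend over the new caps, and the spaces $\bar H$ of the pieces are unchanged.

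We now remove the blocks in order of decreasing depth, keeping the following properties.
\begin{itemize}
\item The remaining blocks and their joints are unchanged.
\item The sides of each remaining class are linked, alternately by joints and by annuli, into one path or cycle, and the twist numbers of its curves add up to zero.
\item For each remaining flipped $W$, the double cover of $F\setminus W$ and the lift of $\phi$ are defined, and are unchanged over the remaining pieces.
\end{itemize}
Initially the second property holds by Proposition~\ref{p:classes} and Lemma~\ref{l:twist}.

Let $\be$ be a remaining block of greatest depth. By~\eqref{e:depth}, the classes of its long joints have no short joints left. So the sides of each long joint of $\be$ are joined directly, by annuli with twist number zero. Let $\Si$ be the union of $\be$ and these annuli. Then $\phi$ permutes the components of $\Si$ transitively, and $\del\Si$ consists of the short joints of $\be$. We shall compress $\Si$ equivariantly to a union of annuli with twist number zero which join the sides of each short joint. The compressing curves will be $W$--even for every remaining flipped $W\neq\be$. This preserves the three properties. When all blocks have been removed the surface is empty, and $\phi$ has been extended over a union of handlebodies.

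{\em First case: $\be$ is large.}
By Lemma~\ref{l:large} there is one long joint. Its circles are matched in two ways, by $\tau$ and by the annuli, and both matchings commute with $\phi$. If the joint is folded they agree, since a cyclic orbit has only one free involution commuting with the action. Otherwise we make them agree by composing $\tau$, on one half of $\be$, with a power of $\phi$. Since the twist number is zero, $\Si$ is equivariantly the double of $S=\be/\tau$ along these circles.

Thus $\Si$ lies in the boundary of an interval bundle $S\times I$ over which $\phi$ extends. The rest of the boundary consists of the required annuli. This interval bundle is a compression along doubled arcs. Let $W\neq\be$ be flipped. On $\Si$, the class $\chi_W$ and the pull--back of its restriction to a $\theta$--invariant half are both $\theta$--invariant, and they have the same boundary values. So they are equal, and $\chi_W$ vanishes on doubled arcs.

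{\em Second case: $\be$ is periodic.}
Since the twist numbers vanish, we may take $\phi$ to be periodic on $\Si$. Cap off one component of $\Si$, and let $\bZ/n$ be the group generated by the first return map. The quotient is a sphere, because $1$ is not an eigenvalue of $\phi$. Mark on it the branch points and the centres of the caps. Each marked point has a local monodromy in $\bZ/n$, whose order we call the order of the point. These monodromies generate $\bZ/n$ and add up to zero. The eigenspace of a nontrivial character $\om$ in the cohomology of the capped component has dimension $N(\om)-2$, where $N(\om)$ is the number of marked points at which $\om$ is nontrivial.

Since $\det(\phi-1)=\pm1$, we have $N(\om)=2$ when $\om$ has prime power order. So each prime factor of $n$ divides the orders of exactly two marked points. A map of finite order with an invariant rational Lagrangian has square characteristic polynomial. This applies to $\bar H(\be;\bQ)$, and passing to $\bar H(\Si;\bQ)$ multiplies the polynomial by a square. So $N(\om)$ is always even. Applying this to characters whose order is a product of two primes, we see that the pairs of points belonging to two primes are equal or disjoint. Hence the points of order greater than one fall into {\em cone pairs} with opposite monodromies, and different cone pairs have coprime orders. An unfolded short joint is either a cone pair or a pair of points of order one.

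Fix a remaining flipped $W$. The lift of the first return map and the covering involution $\sigma$ generate an abelian extension of $\bZ/n$ by $\langle\sigma\rangle$. Each marked point has a monodromy $y$ in this group. If the point has order $d$, then $dy=\sigma$ when it is a $W$--odd side, and $dy=0$ otherwise. We call the point {\em odd} or {\em even} accordingly. For a cone pair, $y+y'$ equals $0$ or $\sigma$. In the second case call the pair {\em mismatched}. By Proposition~\ref{p:twisted}, $N(\om)$ is even also for the characters with $\om(\sigma)=-1$.

Consider a mismatched pair of order $d$, and multiply such a character by the characters of $\bZ/n$ of order dividing $d$. Its values at the other marked points do not change. Its values at the pair are $u$ and $-u^{-1}$, where $u$ runs over all solutions of $u^d=\om(dy)$. So either all these solutions lie in $\{\pm1\}$, or none does. It follows that $d$ is even, and that either both points are odd, or both are even and $d=2$. In particular at most one pair is mismatched, and the two points of any cone pair have the same parity. Since the monodromies add up to zero, there is a mismatched pair exactly when the number of odd points of order one is odd.

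If $\be$ has no folded $W$--odd short joint, those points come in pairs, and nothing is mismatched. Suppose that it has one. By Lemma~\ref{l:unique} this is the only odd marked point, so it has order one. Therefore there is a mismatched pair, and this pair has order two. Suppose that the pair is a joint. Its sides then have $m$ circles each, where the folded side has $2m$. The map $\phi^m$ exchanges the halves of the folded joint, so it flips $W$. The mismatch says that its lift preserves the sheets over one side of the pair and exchanges them over the other. This contradicts Proposition~\ref{p:poles}.

Every folded short joint of $\be$ is odd for some flipped $W$, and that $W$ is still present by~\eqref{e:depth}. We conclude that all folded short joints have order one. Moreover, if there are any, then there is a cone pair of order two, and its points are not sides.

Choose disjoint disks in the quotient sphere, one around each cone pair and one around each unfolded joint of order one. Enlarge the disk around the pair of order two so that it contains all folded short joints. The boundaries of these disks have trivial monodromy in $\bZ/n$. By the discussion above, they also have trivial monodromy in the extension associated with each $W$. Compress along their preimages.

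What remains consists of cyclic covers of spheres branched over at most two points. They are spheres, with holes at the sides. Away from the enlarged disk they have no holes, or they are the required annuli. Over the enlarged disk we find spheres with a rotation of order two, in which each folded joint gives two holes exchanged by the rotation. Separate these pairs of holes by invariant circles of latitude. These circles are $W$--even, and compressing along them gives the remaining annuli. The map is periodic on all these annuli, so their twist numbers are zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Clearly (1) implies (2). That (3) implies (4) is due to Casson and Gordon~\cite{CG83}; see also~\cite[Theorem~1.7]{AR26}. That (4) implies (1) follows from Freedman's theorem~\cite{FQ90}.

Assume (2). The disk has a tubular neighbourhood~\cite{FQ90}. Its exterior $X$ is bounded by the zero surgery on $K$ and has the $\bF_2$--homology of a circle. The meridian is an odd multiple $d$ of a generator of $H_1(X;\bZ)/{\rm torsion}\cong\bZ$. So the infinite cyclic cover $\widetilde X$ is bounded by $F\times\bR$, where $F$ consists of $d$ copies of the closed fibre. These are permuted cyclically by a map $\phi$ whose first return is the closed monodromy, and $\det(\phi-1)=\pm\De_K(1)=\pm1$. By the exact sequence of the cover, $t-1$ is invertible on $H_i(\widetilde X;\bF_2)$ for $i>0$. These modules are finitely generated over $\bF_2[t^{\pm1}]$, hence finite, and for $i=1,2$ they surject onto $H_i(G;\bF_2)$. So $X$ is a filling, and Theorem~\ref{t:filling} gives (3).
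\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:group}]
We use two results of Agol and Ren, which extend~\cite{CL85} and~\cite{Mi94}. First, a fibered knot has finitely many predecessors for $\leq_h$; they are fibered, and there is an algorithm to list them~\cite[Corollary~1.11]{AR26}. Second, if a connected sum of prime fibered knots $K_i$ is handle--ribbon, then there are knots $K_{i,j}$ with $\#_jK_{i,j}\leq_hK_i$ for each $i$, such that the whole collection splits into pairs $\{J,-J\}$~\cite[Theorem~1.13]{AR26}.

By the first result and Freedman's theorem, a fibered knot is topologically concordant to a minimal one. The prime summands of a minimal knot are minimal, so the chosen knots generate the subgroup. Suppose that a connected sum of prime, minimal fibered knots $K_i$ is topologically slice. By Theorem~\ref{t:main} it is handle--ribbon. In the second result, minimality and primeness force $K_i$ to be the only nontrivial knot among the $K_{i,j}$. So the $K_i$ split into pairs $\{J,-J\}$. Thus the only relations among the chosen knots are $2J=0$ for $J=-J$.
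\end{proof}

\begin{proof}[Proof of Corollaries~\ref{c:order} and~\ref{c:braid}]
By Theorem~\ref{t:group}, a torsion element of the subgroup is represented by a connected sum of negative amphichiral knots, and has order at most two. By Theorem~\ref{t:main}, the order of $K$ is then found by checking whether the unknot is among the predecessors of $K$ and of $K\# K$. A minimal knot has no summand $J\#-J$ with $J$ nontrivial. So by Theorem~\ref{t:group} a minimal fibered knot is determined by its class in $\Ct$. This proves Corollary~\ref{c:order}.

Let $K$ be a 3--braid knot of finite order in $\C$. By~\cite[Theorem~1.1]{Li17} it is ribbon or lies in Family~(3), and in the second case it is fibered. Corollary~\ref{c:braid} now follows from Theorem~\ref{t:main} and Corollary~\ref{c:order}.
\end{proof}

\end{document}
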